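\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defe}[thm]{Definition}

\newcommand{\nc}{\newcommand}
\nc{\bC}{\mathbb C}\nc{\bZ}{\mathbb Z}\nc{\bQ}{\mathbb Q}\nc{\bL}{\mathbb L}
\nc{\fg}{\mathfrak g}\nc{\hg}{\widehat{\mathfrak g}}\nc{\fL}{\mathfrak L}
\nc{\fj}{\mathfrak j}\nc{\fk}{\mathfrak k}\nc{\fn}{\mathfrak n}\nc{\fs}{\mathfrak s}
\nc{\ft}{\mathfrak t}\nc{\fq}{\mathfrak q}\nc{\fz}{\mathfrak z}\nc{\fZ}{\mathfrak Z}
\nc{\LG}{\check G}\nc{\ct}{\check{\mathfrak t}}\nc{\tphi}{\tilde\phi}
\nc{\cO}{\mathcal O}\nc{\cP}{\mathcal P}\nc{\cB}{\mathcal B}\nc{\cQ}{\mathcal Q}
\nc{\cC}{\mathcal C}\nc{\cD}{\mathcal D}\nc{\cE}{\mathcal E}\nc{\cF}{\mathcal F}
\nc{\Op}{\mathrm{Op}}\nc{\Vac}{\mathrm{Vac}}\nc{\Ind}{\mathrm{Ind}}
\nc{\End}{\mathrm{End}}\nc{\Res}{\mathrm{Res}}\nc{\Ad}{\mathrm{Ad}}\nc{\ad}{\mathrm{ad}}
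\nc{\gr}{\mathrm{gr}}\nc{\Sym}{\mathrm{Sym}}\nc{\Spec}{\mathrm{Spec}}
\nc{\Vect}{\mathrm{Vect}}\nc{\Whit}{\mathrm{Whit}}\nc{\IndCoh}{\mathrm{IndCoh}}
\nc{\gmod}{\hg\text{-}\mathrm{mod}}

\begin{document}

\begin{abstract}
Yi conjectured that the central support of the critical level module induced from a Yu datum is the space of opers on one irreducible formal connection, and proved this for toral data. We prove the conjecture for every datum whose last twisted Levi subgroup is an elliptic torus. These data account for all irreducible connections, and data whose last twisted Levi subgroup is not a torus give only reducible ones. We then prove the Frenkel--Gaitsgory conjecture for irreducible connections: the category of modules whose central character is an oper on such a connection is equivalent to a category of twisted $D$-modules that depends only on the connection.
\end{abstract}

\title{An explicit local geometric Langlands for supercuspidal representations: all irreducible connections}
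\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Yu data and central supports}
Let $G$ be a simply connected simple group over $\bC$ with dual group $\LG$, and put $F=\bC(\!(t)\!)$. Let $\hg$ be the affine algebra at the critical level. By Feigin and Frenkel, the center $\fZ$ of its completed enveloping algebra is the ring of functions on the space $\Op$ of $\LG$-opers on the punctured disk. Write $\Op(\nabla)$ for the set of opers with underlying connection $\nabla$. For $\chi\in\Op(\nabla)$, the loop group $LG$ acts on the category $\gmod_\chi$ of smooth modules with central character $\chi$. Frenkel and Gaitsgory \cite{FG} proposed this category as the local Langlands correspondent of $\nabla$, and conjectured that it depends only on $\nabla$.

Yi \cite{Yi} carried Yu's construction of supercuspidal representations \cite{Yu} over to this setting. A Yu datum with twisted Levi subgroups $G\supset G_1\supset\dots\supset G_n$ gives a subgroup $J\subset LG$, a representation $\tphi$ of $J$, and an induced $\hg$-module $\Vac_{\fj,\tphi}$. The \emph{central support} of a module is the spectrum of the image of $\fZ$ in its endomorphism ring. Conjecture 1 of \cite{Yi} makes four predictions:
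\begin{itemize}
\item the central support of $\Vac_{\fj,\tphi}$ is $\Op(\nabla)$ for an irreducible $\nabla$;
\item equivalent data have the same central support;
\item all irreducible connections occur;
\item the correspondence agrees with Kaletha's.
\end{itemize}
Theorem 3 of \cite{Yi} proves this when $n=1$ and $G_1$ is an elliptic torus. The connections obtained are the irreducible isoclinic ones.

\subsection{Main results}
Our first theorem settles the conjecture.

\begin{thm}\label{t:main}
Take a Yu datum in which $G_n=S$ is an elliptic maximal torus. Let $\phi$ be the product of its characters, restricted to $S$, and let $A\frac{dt}{t}$ be the polar part of $d\phi$.
\begin{itemize}
\item[(i)] Exactly one formal $\LG$-connection $\nabla_\phi$ has irregular type $A\frac{dt}t$, and it is irreducible. Every irreducible connection arises in this way, from a pair $(S,A)$ that is unique up to $G(F)$-conjugacy.
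\item[(ii)] The central support of $\Vac_{\fj,\tphi}$ is reduced, and its set of points is $\Op(\nabla_\phi)$.
\item[(iii)] The center surjects onto $\End\Vac_{\fj,\tphi}$. This is a polynomial ring, and $\Vac_{\fj,\tphi}$ is free over it. For each $\chi\in\Op(\nabla_\phi)$ the quotient $\bL_\chi=\Vac_{\fj,\tphi}/\ker\chi$ is simple, and in particular nonzero.
\end{itemize}
For a Yu datum in which $G_n$ is not a torus, every oper in the central support is reducible.
\end{thm}

The last sentence shows that the conjecture can hold only for the data covered by (i)--(iii). Our second theorem describes the whole category $\gmod_\chi$. Choose the Lagrangians in the definition of $J$ to be stable under $S(F)$, which is always possible, and put $H=S(F)J$. Let $D_{\mathrm{crit}}(LG/H,\tphi)$ be the category of critically twisted $D$-modules on $LG$ that are equivariant for $H$ against $\tphi$, extended trivially over the finite group $H/J$.

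\begin{thm}\label{t:FG}
For every $\chi\in\Op(\nabla_\phi)$, the functor
\[
D_{\mathrm{crit}}(LG/H,\tphi)\longrightarrow\gmod_\chi,\qquad \cF\mapsto\cF\star\bL_\chi
\]
is an $LG$-equivariant, t-exact equivalence of DG categories. Consequently, for an irreducible connection $\nabla$, neither the DG category $\gmod_\chi$ nor its abelian heart depends on $\chi\in\Op(\nabla)$.
\end{thm}

The DG version of $\gmod_\chi$ is recalled in \S\ref{ss:recall}. We make no claim about the Frenkel--Gaitsgory conjecture for reducible connections.

\subsection{Method and earlier work}
The epipelagic case of Theorem \ref{t:main}(ii) is due to Chen and Yi \cite{CY}. Yi's proof in the toral case rests on the fact that the relevant central elements act through their symbols. With several depths the lower order terms matter, so we argue differently. A type defines a non-archimedean norm on the vacuum vertex algebra, and this norm bounds the poles of all fields. On the center it agrees with a Gauss norm pulled back along the Miura transformation. A splitting argument for connections then recovers the irregular type. For split tori, the Miura transformation was applied to irregular modules by means of Wakimoto modules in \cite{FFT,Kam}. The norm takes the place of those modules, which are not available for elliptic tori. Our polar data are a form of those of Ng\^o and Yun \cite{NY}.

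Theorem \ref{t:FG} was posed as a goal in the isoclinic case in \cite{Yi}, which suggested inducing from the type. The corresponding statement for regular opers is due to Raskin \cite{R3} and Raskin--Yang \cite{RY}, following \cite{FG}. Our exhaustion argument adapts those of Moy--Prasad \cite{MP}, Kim \cite{Kim} and Fintzen \cite{Fi}. Its first step for categories is Yang's theorem \cite{Ya1}. In \cite{Ya2}, Yang announces forthcoming work, partly with Dhillon and Varshavsky, that builds categorical representations of $LG$ by induction from twisted Levi subgroups. Propositions \ref{p:exh} and \ref{p:ind} should overlap with that work, and we prove them here. The idea of obtaining t-exactness from the same descent as generation comes from \cite{R3}.

\subsection{Organization of the article}
In \S\ref{s:polar} we describe types and irreducible connections by polar data. In \S\ref{s:lattice} we construct the integral form of the vertex algebra that defines the norm, and in \S\ref{s:bounded} we study the opers that are bounded for it. Theorem \ref{t:main} is proved in \S\ref{s:support} and Theorem \ref{t:FG} in \S\ref{s:FG}. Only \S\ref{s:FG} uses DG categories.

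\subsection*{Notation}
We write $(\ ,\ )$ for the Killing form and $\kappa=-\frac12(\ ,\ )$ for the critical level. A Cartan subalgebra $\ft\subset\fg$ is identified with $\ct=\ft^*$ by the Killing form, and $W$ is the Weyl group. Given a Borel subgroup $\check B=\check T\check N$ of $\LG$, we write $\check B_-=\check T\check N_-$ for its opposite and $p_{-1}$ for the sum of the negative simple root vectors. A connection is irreducible if it has no horizontal reduction to a proper parabolic subgroup.

\section{Polar data}\label{s:polar}

\subsection{Types}
\subsubsection{}
Fix a maximal torus $T_0\subset G$ and a point $x\in X_*(T_0)\otimes\bQ$. Let $\sigma$ be conjugation by $\exp(2\pi ix)$, and for $p\in\bQ$ let $\fg_p$ be its $e^{2\pi ip}$-eigenspace. Conjugation by $t^x$ identifies $\fg(F)$ with
\[
\fL=\widehat{\bigoplus}_p\,\fL_p,\qquad\fL_p=\fg_pt^p .
\]
The $\fL_{\ge p}$ are the Moy--Prasad lattices at $x$. We identify $\fL$ with its dual by $\langle X,X'\rangle=\Res(X,X')\frac{dt}t$. The central extension splits canonically over $\fL_{>0}$.

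\begin{defe}
A \emph{polar datum} is a pair $(x,A)$, where $A=\sum_{r>0}A_rt^{-r}$ is a finite sum and the $A_r\in\fg_{-r}$ are commuting semisimple elements.
\end{defe}

Let $G^{\le s}$ and $G^{<s}$ be the centralizers of $\{A_r\}_{r>s}$ and $\{A_r\}_{r\ge s}$. Put $G^0=G^{\le0}$. For $s>0$ let $\fg^s$ be the orthogonal complement of $\fg^{<s}$ in $\fg^{\le s}$. Then $\fg=\fg^0\oplus\fq$, where $\fq=\bigoplus_{s>0}\fg^s$. All these subspaces are $\sigma$-stable, and we use the same superscripts for the corresponding parts of $\fL$. We have
\begin{equation}\label{eq:br}
[\fg^r,\fg^s]\subset\fg^s\ \ (r<s),\qquad[\fg^s,\fg^s]\subset\fg^{\le s}.
\end{equation}
On $\fg^s$, the operator $\ad A_r$ is zero for $r>s$ and invertible for $r=s$. Thus $\omega_s(X,X')=(A_s,[X,X'])$ is a symplectic form on $\fg^s$ for $s>0$. Put $\psi=\psi_A=\langle A,\cdot\rangle$. Then
\begin{equation}\label{eq:psi}
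\psi([\fL^r_p,\fL^s_q])=0\quad\text{unless}\quad r=s>0\ \text{ and }\ p+q\le r .
\end{equation}
For $r=s=p+q$ this pairing is $\omega_r$, and it is perfect.

Choose Lagrangians $\ell_r\subset\fL^r_{r/2}$ for $r>0$, and define
\[
\fj_+=\bigoplus_{r\ge0}\fL^r_{>r/2},\qquad\fj=\fj_+\oplus\bigoplus_{r>0}\ell_r .
\]
By \eqref{eq:br} and \eqref{eq:psi}, these are subalgebras and $\psi$ is a character of both.

\subsubsection{}\label{sss:elliptic}
We call $(x,A)$ \emph{regular} if $G^0$ is a torus $T$. In this case $\fs=\fL^0$ is the Lie algebra of a maximal torus $S$ of $G_F$. We call $(x,A)$ \emph{elliptic} if moreover $T^\sigma$ is finite. Then $S$ is elliptic, $x$ is the unique point of its building, and $S(F)=T^\sigma\ltimes\exp\fs_{>0}$.

In the elliptic case the $\ell_r$ can be chosen $T^\sigma$-stable, as in \cite[\S6.1]{Yi}. Indeed, each $\sigma$-orbit $O$ of roots contributes at most a line to $\fL^r_{r/2}$. This line is $T^\sigma$-stable and pairs only with the line of $-O$. The form is symplectic, so $O\ne-O$ for these orbits, and we take one line from each pair.

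\subsubsection{}\label{sss:Yu}
Every Yu datum gives a polar datum. Its point $x$ is rational, and after conjugation it lies in the apartment of $T_0$. Over a splitting field, the connected center of $G_n$ extends to a subtorus of the reductive model attached to $x$. This subtorus is conjugate to its constant special fiber under the first congruence subgroup. That subgroup is pro-unipotent, so the conjugating element can be chosen Galois invariant. We may therefore assume that the center of $\mathrm{Lie}\,G_n$ is graded.

Let $A$ be the polar part of $\sum_id\phi_i$, where $\phi_i$ is the character of $G_i$, of depth $r_i$. Genericity of the $\phi_i$ says that $\mathrm{Lie}\,G_i=\fL^{<r_i}$, so $\mathrm{Lie}\,G_n=\fL^0$. The representation $\tphi$ restricts to a multiple of $\psi$ on $\fj_+$. If $G_n$ is an elliptic torus, then $(x,A)$ is elliptic and $(\fj,\psi)$ is the type $(\fj,\tphi)$ of \cite[\S3.1]{Yi}. Conversely, an elliptic polar datum gives a Yu datum, by decomposing $A$ along the centers of the $\fL^{<r}$.

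\subsection{Irreducible connections}
Put $\cQ=\bigoplus_{r\in\bQ_{>0}}\bC t^{-r}$. Choosing a Cartan subalgebra that contains the $A_r$, we obtain a class $[A]\in(\ct\otimes\cQ)/W$. A connection has \emph{irregular type} $[A]$ if over $\overline F$ it is gauge equivalent to $d+(A+D)\frac{dt}t$, with $D\in\check\fg$ commuting with $A$.

\begin{lem}\label{l:irr}
\begin{itemize}
\item[(i)] A connection is irreducible if and only if its irregular type is $[A]$ for an elliptic datum $(x,A)$. Each such type belongs to exactly one connection.
\item[(ii)] If $(x,A)$ is elliptic and $(x',A')$ is a polar datum with $[A']=[A]$, then the two data are $G(F)$-conjugate.
\end{itemize}
\end{lem}
\begin{proof}
(i) By \cite[\S9]{BV}, a connection amounts to a conjugacy class of pairs $(A,\theta)$. Here $A\in\ct\otimes\cQ$, and the formal monodromy $\theta\in\LG$ satisfies $\Ad_\theta A_r=e^{-2\pi ir}A_r$. The differential Galois group is generated by $\theta$ and the smallest torus whose Lie algebra contains the $A_r$. This torus is central in the centralizer $\check M$ of $A$.

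Suppose that $\check M$ is not a torus. By Steinberg's theorem, $\theta$ preserves a Borel subgroup of $\check M$. So the Galois group normalizes a nontrivial connected unipotent group, and by Borel--Tits it lies in a proper parabolic subgroup.

Suppose that $\check M=\check T$. Then $\theta$ lifts an element $w\in W$ determined by $A$. The Galois group is reductive, with centralizer $\check T^w$. It is therefore irreducible exactly when $w$ is elliptic. In that case all lifts of $w$ are $\check T$-conjugate, so $A$ determines the connection. Finally, a lift of $w$ to $G$ has finite order, so it is conjugate to some $\exp(2\pi ix)$. This makes $A$ part of an elliptic datum.

(ii) As elements of $\fg(F)$, both $A$ and $A'$ are regular semisimple, and they are conjugate over $\overline F$. They are conjugate over $F$ because $H^1(F,S)=0$. The conjugating element identifies the two elliptic tori, and hence the points of their buildings.
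\end{proof}

\section{An integral form of the vacuum module}\label{s:lattice}

Fix a polar datum $(x,A)$ and a Cartan subalgebra $\ft$ containing the $A_r$. Choose $m$ with $mx\in X_*(T_0)$ and $mr/2\in\bZ$ whenever $A_r\neq0$. We write $z$ for the variable of vertex operators, and regard opers and $A$ as functions of $z$. Put $u=z^{1/m}$, $\cO=\bC[\![u]\!]$ and $E=\bC(\!(u)\!)$.

\subsection{Recollection on the center}\label{ss:center}
Let $V$ be the vacuum vertex algebra at the critical level, with vacuum vector $|0\rangle$ and center $\fz$. By Feigin and Frenkel, $\fz$ is the ring of differential polynomials in the coefficients $v_i$ of the canonical form $\partial_z+p_{-1}+\sum v_ip_i$ of an oper. The coefficients of the fields $Y(f,z)$, $f\in\fz$, lie in $\fZ$. For an oper $\chi$, the series $\chi(f)=\chi(Y(f,z))$ is the value of the differential polynomial $f$ on $\chi$.

Let $\pi$ be the ring of differential polynomials in a $\ct$-valued function $\lambda$. We identify it with the subspace of $V$ generated by $\ft$. Order a PBW basis of $V$ according to a triangular decomposition $\fn\oplus\ft\oplus\fn'$, and let $\mu:V\to\pi$ be the coordinate projection. For each $\check B\supset\check T$ the decomposition can be chosen so that $\mu|_\fz$ is pullback along the Miura transformation
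\[
\lambda\longmapsto\partial_z+p_{-1}+\lambda .
\]
See \cite[\S8.3]{Fr} and \cite[Chapter 13]{Mo}. The sign of $\lambda$ fixes the normalization of the Feigin--Frenkel isomorphism. It is the one used in \cite{Yi}, where the symbols of the $v_i$ are the Kostant coordinates.

Li's operator $\Delta(-x,z)$ turns a smooth module $M$ into a $\sigma$-twisted $V$-module \cite{Li}. From now on $Y$ denotes the twisted fields. For $X\in\fg_p$ we have $Y(X,z)=\sum_{q\in p+\bZ}X_qz^{-q-1}$, where $X_q$ is the action of $Xt^q\in\fL$, up to adding a scalar when $q=0$. Central vectors are fixed by $\Delta$, so their fields do not change. We extend $Y$, $\mu$ and $\chi$ linearly to $V_E=V\otimes E$ and $\fz_E=\fz\otimes E$.

\subsection{The lattice}
For $X\in\fg^r$ and $f=\sum f_n\xi^n\in\bC(\!(\xi)\!)$, define an operator on $V_E$ by
\begin{equation}\label{eq:Xf}
X[f]=z^{r/2}\Big(\sum_nf_nz^{-n}X_{(n)}-\Res_{\xi=0}\,f\cdot(A(z+z\xi),X)\frac{d\xi}{1+\xi}\Big).
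\end{equation}
Here $X_{(n)}$ are the usual modes on $V$, and $A(z+z\xi)=\sum A_sz^{-s}(1+\xi)^{-s}$. The residue vanishes if $r>0$. If $f\in\bC[\![\xi]\!]$, then $X[f]$ kills $|0\rangle$ and all of $\fz_E$.

Let $X'\in\fg^s$, and write $[X,X']=\sum_jX''_j$ with $X''_j\in\fg^j$. Then
\[
[X[f],X'[g]]=\sum_jz^{\frac{r+s-j}2}X''_j[fg]
+z^{\frac{r+s}2}\Res\Big(fg\,(A(z+z\xi),[X,X'])\frac{d\xi}{1+\xi}+\kappa(X,X')\,g\,df\Big).
\]
By \eqref{eq:br} and \eqref{eq:psi}, all coefficients lie in $\cO$. So the $X[f]$ and $1$ span a Lie algebra over $\cO$. Let $V_\cO\subset V_E$ be the module that it generates from $|0\rangle$. It has an $\cO$-basis of ordered monomials in the $X[\xi^{-k}]$, $k\ge1$. Put $\fz_\cO=\fz_E\cap V_\cO$.

Modulo $u$, the operators with $X\in\fq$ form a Heisenberg algebra. Its form on $\fg^r(\!(\xi)\!)$ is $\omega_r(X,X')\Res fg(1+\xi)^{-r-1}d\xi$, for which $\fq[\![\xi]\!]$ is Lagrangian. The operators with $X\in\fg^0$ form an affine algebra, which acts on the Heisenberg algebra by the adjoint action. Filter $\overline V=V_\cO/uV_\cO$ by \emph{height}, the number of factors from $\fg^0$ in a monomial. Then
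\[
\gr\overline V=\Sym(\xi^{-1}\fg^0[\xi^{-1}])\otimes\mathrm{Fock},
\]
where the second factor is the Fock module of the Heisenberg algebra.

\begin{prop}\label{p:est}
Let $v$ be a vector in a smooth module $M$ on which $\fj_+$ acts by $\psi$. Then $Y(a,z)v\in M[\![u]\!]$ for all $a\in V_\cO$.
\end{prop}
\begin{proof}
Let $X\in\fg^r\cap\fg_p$, and normalize $p$ modulo $\bZ$ by $r/2<p\le r/2+1$. Put $X^{(k)}=X[(1+\xi)^p\xi^{-k}]$ for $k\ge1$. By the PBW theorem, products of these operators applied to $|0\rangle$ span $V_\cO$. The Borcherds identity for twisted modules reads
\[
\sum_{j\ge0}\binom pjz^{p-j}Y(X_{(j-k)}a,z)=\sum_{j\ge0}\binom{k+j-1}j\Big(z^jX_{p-k-j}Y(a,z)-(-1)^kz^{-k-j}Y(a,z)X_{p+j}\Big).
\]
Apply it to $v$ and multiply by $z^{r/2+k-p}$. We have $X_{p+j}v=(A_{p+j},X)v$ and $(-1)^{k-1}\binom{k+j-1}j=\binom{-j-1}{k-1}$. So the terms containing $X_{p+j}$ add up to the scalar that is subtracted in \eqref{eq:Xf}, times $Y(a,z)v$. Hence
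\begin{equation}\label{eq:rec}
Y(X^{(k)}a,z)v=\sum_{j\ge0}\binom{k+j-1}jz^{r/2-q_j}X_{q_j}Y(a,z)v,\qquad q_j=p-k-j .
\end{equation}
Since $q_j\le r/2$, the proposition follows by induction on the number of factors.
\end{proof}

\subsection{Comparison with the Miura transformation}
Put $\delta=z\partial_z$ and $y=z\lambda-A$. For $h\in\ft$ let $y_h$ be the corresponding coordinate of $y$, so that $y_h=h[\xi^{-1}]|0\rangle$. The projection $\mu$ sends each ordered monomial in the $X[\xi^{-k}]$ to itself or to zero. It therefore maps $V_\cO$ onto the polynomial ring
\[
\pi_\cO=\cO[\delta^ky_h\mid k\ge0],
\]
where $h$ runs through a basis of $\ft$.

\begin{prop}\label{p:isom}
Let $f\in\fz_\cO$ be nonzero modulo $u$. Its leading term in $\gr\overline V$ lies in $\Sym(\xi^{-1}\fg^0[\xi^{-1}])\otimes1$. The restriction of this term to $\ft[\![\xi]\!]$ is nonzero, and it is the top degree part of $\mu(f)\bmod u$. In particular $\mu$ is injective on $\fz_E$, and
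\[
\fz_\cO=\{f\in\fz_E\mid\mu(f)\in\pi_\cO\}.
\]
\end{prop}
\begin{proof}
The operators of $\fg[\![\xi]\!]$ preserve the height filtration and kill $f$. On $\gr\overline V$, the subspace $\fq[\![\xi]\!]$ acts only on the Fock factor, where its invariants are the vacuum line. This proves the first claim.

The leading term is then an invariant polynomial function on $\fg^0[\![\xi]\!]$. Every element of $\fg^0[\![\xi]\!]$ with regular semisimple constant term is conjugate into $\ft[\![\xi]\!]$. So the restriction is nonzero. Monomials of smaller height are sent by $\mu$ to polynomials of smaller degree. The last assertions follow by rescaling a nonzero element of $\fz_E$ so that it is integral and nonzero modulo $u$.
\end{proof}

\section{Bounded opers}\label{s:bounded}

Let $\cP$ be the completion of $\pi\otimes E$ for the Gauss norm with unit ball $\pi_\cO$. Let $\cB\subset\cP$ be the closure of $\mu(\fz_E)$. The derivation $\delta$ has norm at most $1$ and preserves $\cB$. We call an oper $\chi$ \emph{bounded} if $\chi(\fz_\cO)\subset\cO$. By Proposition \ref{p:isom}, a bounded oper extends to a continuous homomorphism $\chi:\cB\to E$ that commutes with $\delta$.

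\subsection{The irregular type}
Let $U$ be a representation of $\LG$. The universal oper in canonical form gives a connection $\nabla=\delta+z(p_{-1}+\sum v_ip_i)$ on $U\otimes\cB$. Over $\cP$, a gauge transformation in $\check N(\cP)$ brings it to the Miura form
\begin{equation}\label{eq:miura}
\delta+zp_{-1}+A+y .
\end{equation}

\begin{lem}\label{l:split}
There is a $\nabla$-stable decomposition $U\otimes\cP=\bigoplus_qU(q)$ into free modules, indexed by the eigenvalues $q\in\cQ$ of $A$ on $U$. The rank of $U(q)$ is the multiplicity of $q$. The summand $U(q)$ consists of the vectors on which the powers of $\nabla-q$ are bounded. In the canonical trivialization, the projectors $e_q$ have entries in $\cB$.
\end{lem}
\begin{proof}
If $\beta$ is a root of $\LG$ with $\beta(A)\ne0$, then $|\beta(A)|>1$, so $\delta+\beta(A+y)$ is invertible on $\cP$. By induction on the height of $-\beta$, a gauge transformation in $\check N_-(\cP)$ removes the components of \eqref{eq:miura} along all negative roots $\beta$ with $\beta(A)\neq0$. A further transformation by $\check\rho(z^{-N})$, with $N$ large, gives the remaining root components norm at most $1$.

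Now $\nabla=\delta+A+C$, where $C$ commutes with $A$ and $\|C\|\le1$. Let $U(q)$ be the eigenspaces of $A$ in this trivialization, and use the sup norm of this trivialization. Then $\|\nabla-q\|\le1$ on $U(q)$. On $U(q')$ with $q'\ne q$, the operator $\nabla-q$ multiplies norms by $|q'-q|>1$. This proves all but the last claim.

For a set $Q$ of eigenvalues put $e_Q=\sum_{q\in Q}e_q$. Suppose that $|Q|\geq2$ and that $e_Q$ preserves the closed subspace $U\otimes\cB$. The latter holds when $Q$ is the set of all eigenvalues. Fix $q_0\in Q$, and let $r$ be the largest pole order of $q-q_0$ for $q\in Q$. For $q\in Q$, the $\bC$-linear operator $\tau=z^r(\nabla-q_0)$ acts on $U(q)$ as a constant $c_q\in\bC$ plus an operator of norm less than $1$. The set $Q'=\{q\in Q\mid c_q=0\}$ is a nonempty proper subset of $Q$.

Choose a complex polynomial $g$ with $g(0)=1$ that vanishes at the nonzero $c_q$. Start from $g(\tau)e_Q$ and iterate the map $e\mapsto3e^2-2e^3$. The sequence converges in norm to $e_{Q'}$, and all its terms preserve $U\otimes\cB$. Hence $e_{Q'}$ and $e_{Q\setminus Q'}$ preserve $U\otimes\cB$. By induction, so does every $e_q$.
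\end{proof}

\begin{prop}\label{p:type}
A bounded oper has irregular type $[A]$.
\end{prop}
\begin{proof}
The matrices $\chi(e_q)$ are horizontal projectors for the connection of $\chi$ on $U\otimes E$. The rank of $\chi(e_q)$ is its trace, which is the multiplicity of $q$. On its image the powers of $\nabla-q$ are uniformly bounded, because $\chi$ is continuous. So $\nabla-q$ preserves a lattice there, and is regular singular. Thus the exponential factors of $U\otimes E$ are the eigenvalues of $A$, with multiplicities.

Let $[A']$ be the irregular type of $\chi$. The elements $A$ and $A'$ define two homomorphisms from $\bC[X^*(\check T)]$ to the group algebra $\bC[\cQ]$, which is a domain. We have shown that they agree on the characters of all representations, that is, on $W$-invariants. Hence they differ by an element of $W$.
\end{proof}

\subsection{The regular case}
Assume that $(x,A)$ is regular. Choose a total order on the additive group $\cQ$, and choose $\check B$ so that $\beta(A)>0$ for all positive roots $\beta$.

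\begin{prop}\label{p:dense}
We have $\cB=\cP$.
\end{prop}
\begin{proof}
We first show that for every $A'\in WA$, the connection \eqref{eq:miura} is $\check N(\cP)$-equivalent to one of the form
\[
\delta+zp_{-1}+\Lambda,\qquad\Lambda\in\ct\otimes\cP,\quad\|\Lambda-A'\|\le1 .
\]
It suffices to pass from $A'$ to $s_\beta A'$ for a simple root $\beta$. Let $e_\beta,h_\beta$ be the corresponding Chevalley generators. The gauge transformation $\exp(-az^{-1}e_\beta)$ gives $\delta+zp_{-1}+\Lambda-ah_\beta$, provided that
\[
a=\beta(\Lambda)-1+\delta a/a .
\]
Since $|\beta(A')|>1$, the right side is a contraction of the ball $\|a-\beta(A')\|\le1$. So a solution exists in this ball, as required.

Let $U$ be irreducible, with lowest weight $\nu$ and with lowest and highest weight vectors $u_-,u_+$. Put $q=\nu(A)$. By the choice of $\check B$, this eigenvalue has multiplicity one. The splittings in Lemma \ref{l:split} are obtained by transformations in $\check B_-(\cP)$. So in the trivialization \eqref{eq:miura} we have $U(q)=\cP u_-$, and hence $e_qu_+=\theta u_-$ for some $\theta\in\cP$.

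Now use the Miura form with $A'=w_0A$, where $w_0$ is the longest element of $W$. There $q$ is the eigenvalue of the highest weight. So $\ker e_q$ is spanned by all the other weight spaces. The vector $u_+$ is the same in both trivializations, since it is fixed by $\check N$. It follows that $e_qu_+$ generates $U(q)$, so $\theta$ is a unit of $\cP$.

The lowest weight coordinate $\ell$ on $U$ is $\check N$-invariant, so it can be computed in the canonical trivialization. By Lemma \ref{l:split}, both
\[
\ell(e_qu_+)=\theta\qquad\text{and}\qquad\ell(\nabla e_qu_+)=\delta\theta+\nu(A+y)\theta
\]
lie in $\cB$. Every unit of $\cP$ has the form $c(1+\epsilon)$ with $c\in E^\times$ and $\|\epsilon\|<1$. Therefore $\theta^{-1}\in\cB$, and $\nu(y)\in\cB$. The lowest weights $\nu$ span $\ct^*$, so $\cB=\cP$.
\end{proof}

\begin{lem}\label{l:miura}
Every oper of irregular type $[A]$ is the Miura transform of $(A+y)/z$ for some $y\in\ct\otimes\bC[\![z^{1/m'}]\!]$ and some $m'$.
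\end{lem}
\begin{proof}
Over $\overline F$ the connection has a horizontal $\check B_-$-reduction whose induced $\check T$-connection is $d+(A+D)\frac{dz}z$. By the Bruhat decomposition, a gauge transformation of the oper by $\check N(\overline F)$ makes this reduction the constant one $w\check B_-$, for some $w\in W$. Then $p_{-1}\in\Ad_w\check{\mathfrak b}_-$, which forces $w=1$. So the oper has become $\partial_z+p_{-1}+\lambda$. Here $\lambda$ differs from $(A+D)/z$ by a logarithmic derivative, which has at most a simple pole.
\end{proof}

\section{Central supports}\label{s:support}

\subsection{Arbitrary polar data}
\begin{thm}\label{t:any}
Let $(x,A)$ be a polar datum. Let $M$ be a smooth module generated by vectors on which $\fj_+$ acts by $\psi$. Then every oper in the central support of $M$ has irregular type $[A]$.
\end{thm}
\begin{proof}
Let $f\in\fz_\cO$. By Proposition \ref{p:est}, the coefficients of the negative powers of $z$ in $Y(f,z)$ kill the generators. They are central, so they kill $M$. Hence every oper in the central support is bounded, and Proposition \ref{p:type} applies.
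\end{proof}

\subsection{Regular polar data}
\begin{thm}\label{t:reg}
Let $(x,A)$ be regular, and let $\Vac$ be the module induced from $(\fj,\psi)$. Then $\fZ$ surjects onto $R=\End\Vac$. The ring $R$ is a polynomial ring, $\Vac$ is free over it, and the fibers of $\Vac$ at the $\bC$-points of $\Spec R$ are simple. These points are exactly the opers of irregular type $[A]$.
\end{thm}
\begin{proof}
\emph{Step 1: central elements.}
Let $h$ run through a basis of $\ft$ consisting of $\sigma$-eigenvectors, and say $h\in\fg_p$. By Propositions \ref{p:dense} and \ref{p:isom}, there is $f_h\in\fz_\cO$ with
\begin{equation}\label{eq:fh}
f_h\equiv h[\xi^{-1}]|0\rangle+(\text{terms of height }0)\pmod u .
\end{equation}
Let $\gamma$ act on $V_E$ by $\sigma$ on $V$ and by $z^q\mapsto e^{-2\pi iq}z^q$ on $E$. It has finite order and preserves $V_\cO$, $\fz_E$ and the height. It multiplies $h[\xi^{-1}]|0\rangle$ by $e^{2\pi ip}$. So we may replace $f_h$ by its projection to this eigenspace without losing \eqref{eq:fh}. As $\sigma$ acts trivially on $\fz$, we then have
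\[
Y(f_h,z)=\sum_{q\in p+\bZ}b_{h,q}z^{-q},\qquad b_{h,q}\in\fZ .
\]

\emph{Step 2: freeness.}
Let $v$ be the generator of $\Vac$. For $X\in\fg^r$, give the operator $X_q-\psi(Xt^q)$ the degree $r/2-q$. By \eqref{eq:br} and \eqref{eq:psi}, this defines a filtration of the affine algebra. In the associated graded algebra the modes of $\fq$ form a Heisenberg algebra,
\[
[X_q,X'_{q'}]=\omega_r(X,X')\,\delta_{q+q',r}\qquad(X,X'\in\fg^r),
\]
which is normalized by the modes of $\ft$.

The module $\Vac$ has a PBW basis consisting of the vectors
\[
(\text{monomial in modes of }\fq)\cdot(\text{monomial in the }h_q,\ q\le0)\cdot v ,
\]
where the modes are taken from a graded complement of $\fj$. All of them have degree at least $0$. We obtain a filtration $F_d\Vac$, indexed by $d\in\frac1m\bZ_{\ge0}$. The monomials with no factor $h_q$ span the irreducible Fock module $\mathrm{Fock}'\subset\gr\Vac$.

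Formula \eqref{eq:rec} shows that for $a\in V_\cO$ the coefficient of $z^d$ in $Y(a,z)v$ lies in $F_d\Vac$. Its class in $\gr_d\Vac$ depends only on $a\bmod u$, and lies in $\mathrm{Fock}'$ if $a$ has height $0$. The same formula gives $Y(h[\xi^{-1}]|0\rangle,z)v=\sum_{q\le0}z^{-q}h_qv$. By \eqref{eq:fh}, for $q\le0$ the vector $b_{h,q}v$ therefore lies in $F_{-q}\Vac$, with class in $h_qv+\mathrm{Fock}'$.

Order the basis first by degree and then by the number of factors $h_q$. Since $b_{h,q}$ is central, replacing each $h_q$ by $b_{h,q}$ changes the basis by a unitriangular transformation. So $\Vac$ is free over the polynomial ring $R'=\bC[b_{h,q}\mid q\le0]$, with a basis consisting of the monomials in modes of $\fq$.

\emph{Step 3: endomorphisms.}
By Step 2, the fiber of $\Vac$ at a $\bC$-point of $\Spec R'$ has associated graded $\mathrm{Fock}'$, as a module over the Heisenberg algebra. So the fiber is simple. It has countable dimension, so an endomorphism $e$ of $\Vac$ acts on it by a scalar. Expand $ev$ in the $R'$-basis. The coefficients of all basis vectors other than $v$ vanish at every $\bC$-point, so they are zero. Hence $R=R'$.

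\emph{Step 4: the support.}
The points of $\Spec R$ have irregular type $[A]$ by Theorem \ref{t:any}. Conversely, let $\chi$ be an oper of this type, and write it as in Lemma \ref{l:miura}. By \eqref{eq:fh} we have $\mu(f_h)=y_h+c_h+u\Theta_h$, with $c_h\in\bC$ and $\Theta_h\in\pi_\cO$. Therefore
\[
y_h+c_h+u\Theta_h(y)=\chi(f_h)=\sum_{q\le0}\chi(b_{h,q})z^{-q}.
\]
For integral $y,y'$ we have $|\Theta_h(y)-\Theta_h(y')|\le|y-y'|$. So the numbers $\chi(b_{h,q})$, $q\le0$, determine $y$, and hence $\chi$. The polynomial ring $R$ has a point with these coordinates. That point also has irregular type $[A]$, so it is $\chi$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
We use the dictionary of \S\ref{sss:Yu}. Part (i) is Lemma \ref{l:irr}. Parts (ii) and (iii) follow from that lemma and Theorem \ref{t:reg}. If $G_n$ is not a torus, then $[A]$ is not regular, and the last assertion follows from Theorem \ref{t:any} and Lemma \ref{l:irr}. \qed

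\smallskip
The remaining predictions of \cite[Conjecture 1]{Yi} follow. Equivalent data have conjugate pairs $(S,\phi)$ by \cite[Corollary 3.7.10]{Kal}, so they have the same central support. As in \cite[\S7.3]{Yi}, agreement with Kaletha's correspondence means that the irregular type is the one that de Rham class field theory attaches to $\phi\circ N_{E/F}$. The differential of this character is $X\mapsto\Res_{u=0}(A,X)\frac{dz}z$, which corresponds to $d+A\frac{dz}z$. This is the irregular type of $\nabla_\phi$.

\section{The Frenkel--Gaitsgory conjecture}\label{s:FG}

\subsection{Recollection on categorical representations}\label{ss:recall}
We use cocomplete DG categories with a strong action of $LG$, as in \cite{Be,R2}. The critical level is integral, so we may suppress the twisting. For a subgroup $K$ and a $K$-category $\cE$, put $\Ind_K^{LG}\cE=D(LG)\otimes_{D(K)}\cE$. This is a sheaf of categories on $LG/K$ with fiber $\cE$.

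Below, $k$ denotes an algebraically closed extension of $\bC$, and $\cD_k=\cD\otimes\Vect_k$. Lemma \ref{l:irr}(ii) and Theorem \ref{t:any} hold over $k$, with the same proofs. A \emph{pair} $(\fk,\psi)$ consists of an open subalgebra of $\fg(k(\!(t)\!))$ contained in a conjugate of some $\fL_{>0}$, and a continuous character of it. We write $\cD_k^{\fk,\psi}\subset\cD_k$ for the full subcategory of objects equivariant for $(\exp\fk,\psi)$.

Let $\cC$ be the renormalized DG category of $\hg$-modules, and put $\mathcal A=\IndCoh^!(\Op)$. We use the following known results.
\begin{itemize}
\item[(F1)] The group $LG$ acts on $\cC$, and $\cC_k^{\fk,\psi}$ is generated by the module induced from $(\fk,\psi)$. The t-structure of $\cC$ is compatible with filtered colimits and with the action. This means that points of $LG$ act t-exactly, the subcategories $\cC_k^{\fk,\psi}$ are stable under truncation, and coaction functors of finite dimensional subquotients are t-exact after shifting by the dimension. See \cite{R1,R2}. The same compatibilities hold for $D$-modules on $LG/H$.
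\item[(F2)] The category $\mathcal A$ acts on $\cC$, commuting with $LG$ and extending the action of $\fZ$. The dual coaction of $\IndCoh^*(\Op)$ is t-exact, and on the heart it records the action of $\fZ$. See \cite[Theorem 11.18.1]{R2} and \cite[\S6]{R3}.
\item[(F3)] Drinfeld--Sokolov reduction gives an equivalence $\Whit(\cC)\simeq\IndCoh^*(\Op)$, where $\Whit$ denotes Whittaker invariants \cite{R1}. It is $\mathcal A$-linear \cite[\S4]{GLC}.
\end{itemize}
Following the construction in \cite[\S6]{R3} (called naive there), the DG version of $\gmod_\chi$ is
\[
\cC_\chi=\mathrm{Fun}_{\mathcal A}(\Vect,\cC),
\]
where $\mathcal A$ acts on $\Vect$ through $\chi$. The forgetful functor $\cC_\chi\to\cC$ is equivariant and conservative, and $\fZ$ acts by $\chi$ on the objects in its image. The cobar construction presents $\cC_\chi$ as a limit along t-exact functors. So $\cC_\chi$ has a t-structure for which the forgetful functor is t-exact, and its heart is the abelian category of smooth modules with central character $\chi$. Since $\IndCoh^*(\Op)$ is dual to $\mathcal A$, (F3) gives
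\begin{equation}\label{eq:whit}
\Whit(\cC_\chi)\simeq\Vect .
\end{equation}

\subsection{Exhaustion}
\subsubsection{}
We call a class $\Sigma$ of pairs \emph{hereditary} if it has the following properties.
\begin{itemize}
\item[(E0)] It contains $(t^n\fg[\![t]\!],0)$ for some $n>0$.
\item[(E1)] It is stable under conjugation and under restriction to open subalgebras.
\item[(E2)] Suppose $(\fk,\psi)\in\Sigma$, and let $\fk\subset\fk'$ with $[\fk',\fk']\subset\ker\psi$. Then $(\fk',\psi')\in\Sigma$ for some extension $\psi'$ of $\psi$, defined over some extension of $k$.
\end{itemize}

\begin{lem}\label{l:classes}
The following classes are hereditary.
\begin{itemize}
\item[(i)] For a nonzero $LG$-category $\cD$, the class of pairs with $\cD_k^{\fk,\psi}\ne0$.
\item[(ii)] Let $\Gamma:\cD\to\cD'$ be a continuous equivariant functor between categories with compatible t-structures as in \textup{(F1)}. Call an object $c$ \emph{bad} if exactly one of $c$ and $\Gamma(c)$ lies in degrees $\ge0$. If $\cD$ has a bad object, take the class of pairs for which $\cD_k^{\fk,\psi}$ contains a bad object.
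\end{itemize}
\end{lem}
\begin{proof}
Every object is the filtered colimit of its $*$-averages over congruence subgroups, and averaging is left t-exact. This gives (E0). Property (E1) is clear.

For (E2) we may assume $\dim\fk'/\fk=1$. After fixing one extension of $\psi$, the group $\mathbb G_a$ acts on $\cD_k^{\fk,\psi}$. The coaction sends an object $c$ to a module $N(c)$ over the Weyl algebra, and the functor $N$ is conservative. In case (ii) we normalize it to be t-exact.

Let $\partial$ be the invariant vector field on $\mathbb G_a$. The average of $c$ against the extension indexed by $a\in k$ is the fiber of $\partial-a$ on $N(c)$. The average against the generic extension is $N(c)\otimes_{k[\partial]}k(\partial)[-1]$. There is an exact triangle
\[
\bigoplus_{a\in k}\operatorname*{colim}_n\ \mathrm{fib}\big((\partial-a)^n\big)\longrightarrow N(c)\longrightarrow N(c)\otimes_{k[\partial]}k(\partial).
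\]
So $c=0$ if and only if all the averages vanish. In case (ii), $c$ lies in degrees $\ge0$ if and only if the averages for $a\in k$ lie in degrees $\ge0$ and the generic average lies in degrees $\ge1$. The functor $\Gamma$ commutes with averaging, so a bad object has an average that is bad up to shift.
\end{proof}

\subsubsection{}\label{sss:free}
Let $\fk\subset\fk'$ with $[\fk',\fk']\subset\fk$, and let $\psi$ be a character of $\fk'$. We call the extension \emph{free} if there is a subspace $Z\subset\fL_{>0}$ such that
\[
[Z,\fk']\subset\fk,\qquad\psi([Z,\fk])=0,
\]
and the map $Z\to(\fk'/\fk)^*$, $X\mapsto\psi([X,\cdot])$, is surjective. In this case $\exp Z$ acts by translations, and transitively, on the extensions of $\psi|_\fk$. So a hereditary class that contains $(\fk,\psi)$ also contains $(\fk',\psi)$.

For a polar datum $(x,A)$ and $s/2<p\le s$, put
\[
\fn_{s+}=\fL^{\le s}_{>s}\oplus\bigoplus_{r>s}\fL^r_{>r/2},\qquad
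\fn_{s,p}=\fL^{<s}_{\ge s}\oplus\fL^s_{\ge p}\oplus\bigoplus_{r>s}\fL^r_{>r/2}.
\]
The first formula also makes sense for $s=0$, and $\fn_{0+}=\fj_+$. By \eqref{eq:br} and \eqref{eq:psi}, these are subalgebras on which $\psi$ is a character. Letting $p$ decrease gives a finite chain
\begin{equation}\label{eq:chain}
\fn_{s+}\subset\fn_{s,s}\subset\dots\subset\fn_{s,p}\subset\dots\subset\fn_{(s-\epsilon)+},
\end{equation}
where $\epsilon>0$ is small. All steps after the first are free: the step that adds $\fL^s_p$ has $Z=\fL^s_{s-p}$. The extension $\fj_+\subset\fj$ is also free, with $Z=\bigoplus_{r>0}\fL^r_{r/2}$.

\begin{prop}\label{p:exh}
Every hereditary class $\Sigma$ contains $(\fj_+,\psi_A)$ for some polar datum $(x,A)$ over some $k$.
\end{prop}
\begin{proof}
Suppose that $A_r=0$ for $r\le s_0$ and that $(\fn_{s_0+},\psi_A)\in\Sigma$. By (E0) and (E1), this holds for $A=0$ and large $s_0$.

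Let $T_1$ be a maximal torus of $(G^0)^\sigma$. After conjugation by $G^\sigma$ we may assume $T_1\subset T_0$. Replacing $x$ by $x+\eta$, with $\eta\in X_*(T_1)\otimes\mathbb R$, shifts the degree of a vector of weight $\beta$ by $\beta(\eta)$. It changes neither $A$ nor the subspaces $\fL^r$ of $\fg(F)$, and $T_1$ remains a maximal torus of $(G^0)^\sigma$.

Consider the set of $(\eta,s)$ with $0\le s\le s_0$ such that, over some $k$, the pair $(\fn_{s+},\psi_A)$ formed at $x+\eta$ lies in $\Sigma$. This set is a union of cells of a locally finite rational polyhedral decomposition. It is periodic under $X_*(T_1)$. It is closed by (E1), because the algebra $\fn_{s+}$ at a given $(\eta,s)$ is contained in those at all nearby points. So the minimum of $s$ is attained at a rational point, which we rename $x$. If $s=0$, we are done.

Assume $s>0$. By (E2), $\Sigma$ contains $\fn_{s+}\oplus\fL^0_s$ with the character $\langle A+Xt^{-s},\cdot\rangle$, for some $X\in\fg^0\cap\fg_{-s}$. The closed $(G^0)^\sigma$-orbits in this space are those of semisimple elements \cite{Vi}. By the Hilbert--Mumford criterion, we may therefore conjugate so that $X=X_0+X_1$, where for some $\eta\in X_*(T_1)$ the element $X_0$ is semisimple of weight $0$ and $X_1$ has positive weights.

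Put $x'=x+\epsilon\eta$ for a small rational $\epsilon>0$, and $A'=A+X_0t^{-s}$. Then $(x',A')$ is a polar datum. In terms of the grading at $x$, its algebra $\fn_{s,s}$ is
\[
\fk\oplus\bigoplus_{r>s}(\fL^r_{r/2})^{\eta>0},\qquad\text{where}\quad\fk=\fn_{s+}\oplus(\fL^0_s)^{\eta\ge0}.
\]
The element $X_1t^{-s}$ pairs trivially with $\fk$, so $(\fk,\psi_{A'})\in\Sigma$ by (E1). The added subspaces are isotropic, and the extension is free with $Z=\bigoplus_{r>s}\fL^r_{r/2}$. Following the rest of \eqref{eq:chain} for $(x',A')$, we find $(\fn_{s'+},\psi_{A'})\in\Sigma$ for some $s'<s$.

By minimality of $s$, we have $X_0\ne0$. So some fundamental invariant, of degree $d$ say, is nonzero on $X_0\in\fg_{-s}$, which forces $ds\in\bZ$. Now repeat the argument with $(x',A',s')$ in place of $(x,A,s_0)$. The successive minima decrease strictly and have bounded denominators, so the process reaches $s=0$.
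\end{proof}

\subsection{Induction from an elliptic type}
From now on $(x,A)$ is elliptic and the $\ell_r$ are $T^\sigma$-stable. Put $J=\exp\fj$ and $H=S(F)J=T^\sigma\ltimes J$.

\begin{lem}\label{l:mackey}
Let $g\in G(k(\!(t)\!))$. If $\psi$ and $g\psi$ agree on $\fj\cap\Ad_g\fj$, then $g\in H(k)$.
\end{lem}
\begin{proof}
We first show that every $\gamma\in A+\fj^\perp$ is $J$-conjugate into $A+\fs_{\ge0}$. We have
\[
\fj^\perp=\fs_{\ge0}\oplus\bigoplus_{r>0}\big([A_rt^{-r},\ell_r]\oplus\fL^r_{>-r/2}\big).
\]
Give $\fL^r_p$ the level $p+r/2$, and suppose that the $\fq$-component of $\gamma$ has level at least $d\ge0$. There is $X\in\fj\cap\bigoplus_{r>0}\fL^r_{r/2+d}$ such that $[X,A]$ cancels its part of level $d$. By \eqref{eq:br}, $\ad X$ sends elements of level $\ge0$ to elements of level $\ge0$ whose $\fq$-component has level greater than $d$. So $\exp X$ raises the level of the $\fq$-component of $\gamma$. The product of the successive corrections converges in $J$.

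The hypothesis says that $A+\fj^\perp$ meets $\Ad_g(A+\fj^\perp)$. After multiplying $g$ by elements of $J$ on both sides, we may assume that it sends an element of $A+\fs_{\ge0}$ to another such element. These elements are regular semisimple, so $g$ normalizes $S$. Its image in $W$ fixes the polar part $A$, and is therefore trivial. Thus $g\in S(k(\!(t)\!))$.
\end{proof}

\begin{prop}\label{p:ind}
For every $LG$-category $\cD$, the action functor
\[
\Phi:\Ind_H^{LG}\cD^{\fj,\psi}\longrightarrow\cD
\]
is fully faithful and has a continuous equivariant right adjoint $\Phi^R$. It is an equivalence on $(\fj,\psi)$-equivariant objects.
\end{prop}
\begin{proof}
Join the chains \eqref{eq:chain} for decreasing $s$, and append the step $\fj_+\subset\fj$. This gives a finite chain from a Moy--Prasad lattice $\fL_{>s}$, on which $\psi=0$, to $\fj$. Attach to its terms $\fn_{s+}$, $\fn_{s,p}$ and $\fj$ the groups
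\begin{align*}
K_{s+}&=(G^{\le s})^\sigma\ltimes\exp\Big(\fL^{\le s}_{>0}\oplus\bigoplus_{r>s}\fL^r_{\ge r/2}\Big),\\
K_{s,p}&=(G^{<s})^\sigma\ltimes\exp\Big(\fL^{<s}_{>0}\oplus\fL^s_{>s-p}\oplus\bigoplus_{r>s}\fL^r_{\ge r/2}\Big),
\end{align*}
and $H$ respectively. The first of these groups is the parahoric subgroup $P$ at $x$.

Let $(\fn,K)$ and $(\fn',K')$ be consecutive terms. By \eqref{eq:br} and \eqref{eq:psi}, the group $K$ normalizes $\fn$ and $\fn'$ and fixes $\psi|_\fn$. So it acts on the affine space $\mathbb A$ of extensions of $\psi|_\fn$ to $\fn'$. We claim that the orbit of $\psi|_{\fn'}$ is closed, with stabilizer $K'$.
\begin{itemize}
\item For the step $\fn_{s+}\subset\fn_{s,s}$, we have $\mathbb A=\fg^{\le s}\cap\fg_{-s}$. The group $K$ acts through the adjoint action of $(G^{\le s})^\sigma$, and our point is the semisimple element $A_s$. Its orbit is closed by \cite{Vi}.
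\item For the other steps, $K'$ fixes $\psi|_{\fn'}$ and $K=\exp(Z)K'$, where $\exp Z$ acts simply transitively on $\mathbb A$. Here $Z=\fL^s_{s-p}$, or in the last step a complement to $\bigoplus\ell_r$ in $\bigoplus\fL^r_{r/2}$.
\end{itemize}

By Fourier transform along $\fn'/\fn$, the category $\cD^{\fn,\psi}$ is a $K$-equivariant sheaf of categories on $\mathbb A$. Its fiber at $\psi$ is $\cD^{\fn',\psi}$. The objects supported on the orbit $K/K'$ form the category $\Ind_{K'}^K\cD^{\fn',\psi}$. As the orbit is closed, their inclusion has a continuous equivariant right adjoint, given by $!$-restriction.

Composing these steps, we see that $\Ind_H^P\cD^{\fj,\psi}\to\cD$ has a continuous equivariant right adjoint. So does $\Ind_P^{LG}\cD\to\cD$, because it is de Rham cohomology along the ind-proper space $LG/P$. This proves the existence of $\Phi^R$.

Consider a $(\fj,\psi)$-equivariant object of $\Ind_H^{LG}\cD^{\fj,\psi}$. By Lemma \ref{l:mackey}, its $!$-fiber at any field-valued point $gH\ne H$ is equivariant for two different characters of $J\cap gJg^{-1}$. So this fiber is zero, and the object is supported at the base point. Hence $\Phi$ is an equivalence on $(\fj,\psi)$-equivariant objects. It follows that the unit $\mathrm{id}\to\Phi^R\Phi$ is an isomorphism on them. The unit is equivariant and these objects generate under the action of $LG$, so $\Phi$ is fully faithful.
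\end{proof}

\subsection{Proof of Theorem \ref{t:FG}}
Let $\chi$ have irregular type $[A]$, and put $\cE=\cC_\chi^{\fj,\psi}$.

\emph{Step 1: only one type occurs.}
Let $(\fj'_+,\psi')$ come from a polar datum $(x',A')$ over $k$, and suppose that $(\cC_\chi)_k$ contains a nonzero $(\fj'_+,\psi')$-equivariant object $c$. Let $M$ be the module induced from this pair. By (F1), the complex $\mathrm{Hom}_{\cC_k}(M,c)$ is nonzero. A central element that kills $M$ acts on it by zero, and also by its value at $\chi$. So $\chi$ lies in the central support of $M$. Theorem \ref{t:any} gives $[A']=[A]$, and by Lemma \ref{l:irr}(ii) the pair $(\fj'_+,\psi')$ is conjugate to $(\fj_+,\psi)$.

Combining this with Proposition \ref{p:exh} and the freeness of $\fj_+\subset\fj$, we obtain:
\begin{itemize}
\item[$(*)$] Let $\Sigma$ be a hereditary class such that $(\cC_\chi)_k^{\fk,\psi'}\neq0$ for all $(\fk,\psi')\in\Sigma$. Then $\Sigma$ contains $(\fj,\psi)$ over some $k$.
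\end{itemize}

\emph{Step 2: the functor $\Phi:\Ind_H^{LG}\cE\to\cC_\chi$ is an equivalence.}
By Proposition \ref{p:ind}, it suffices to show that the $LG$-category $\cD=\ker\Phi^R$ is zero. The same proposition gives $\cD^{\fj,\psi}=0$, and hence $\cD_k^{\fj,\psi}=0$ for all $k$. By Lemma \ref{l:classes}(i) and $(*)$, we get $\cD=0$.

\emph{Step 3: the category $\cE$.}
Let $N$ be the unipotent radical of a Borel subgroup of $G$, with Borel subalgebra $\mathfrak b$. The Whittaker character $\psi_N$ of $LN$ is given by pairing with a principal nilpotent element $f\in\fg(F)$. By Kostant's section and $H^1(F,S)=0$, there is $g\in G(F)$ with $\Ad_gA\in f+\mathfrak b(F)$.

The stabilizer $N_g$ of the point $gH$ in $LN$ is pro-unipotent, so it equals $LN\cap gJg^{-1}$. On its Lie algebra, both $\psi_N$ and $g\psi$ are given by pairing with $\Ad_gA$. Hence the Whittaker objects of $\Ind_H^{LG}\cE$ on the orbit $LN/N_g$ form a copy of $\cE$. The orbit is locally closed, so $*$-extension from it is fully faithful. By Step 2 and \eqref{eq:whit}, we obtain a continuous full embedding $\cE\hookrightarrow\Vect$.

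The category $\cE$ contains the simple module $\bL_\chi$ of Theorem \ref{t:reg}. Therefore $\cE\simeq\Vect$, and $\bL_\chi$ corresponds to a line. The group $J$ acts on $\cE$ through $\psi$. So the action of $H$ is determined by a class in $H^2(T^\sigma,\bC^\times)$, namely the obstruction to making $\bL_\chi$ equivariant. This class vanishes. Indeed, $T^\sigma$ normalizes $(\fj,\psi)$, so it acts on $\Vac$. It commutes with $\fZ$, so it acts on $\bL_\chi$. Thus $\Ind_H^{LG}\cE=D_{\mathrm{crit}}(LG/H,\psi)$, and $\Phi$ becomes the functor $\cF\mapsto\cF\star\bL_\chi$.

\emph{Step 4: t-exactness.}
Let $\Gamma$ be the composition of $\Phi$ with the forgetful functor to $\cC$. Suppose that it has a bad object, in the sense of Lemma \ref{l:classes}(ii). By $(*)$, there is then a bad $(\fj,\psi)$-equivariant object over some $k$. Such an object is $C\otimes\delta_H$, where $C\in\Vect_k$ and $\delta_H$ is the delta module at the base point. Its image is $C\otimes\bL_\chi$. Each of the two lies in degrees $\ge0$ exactly when $C$ does, which is a contradiction.

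So the equivalence $\Phi$ identifies the objects in degrees $\ge0$ on the two sides. It therefore identifies the t-structures. Finally, the category $D_{\mathrm{crit}}(LG/H,\psi)$ does not involve $\chi$, and by Lemma \ref{l:irr} every irreducible connection comes from an elliptic datum. This proves the last assertion of the theorem. \qed

\end{document}
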